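\documentclass{amsart}
\usepackage{amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\w}{\omega}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Hydrostatic Euler Equations without the Sign Condition]{Well-posedness of the Axisymmetric Hydrostatic Euler Equations without the Sign Condition}
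\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the axisymmetric hydrostatic Euler equations, and equivalently the planar ones, are locally well-posed for vorticity in $H^s$, $s>5/2$, under a Penrose type condition on the velocity profiles. The profiles may have inflection points and interior extrema. The result contains the well-posedness theorems of Strain and Wong and of Masmoudi and Wong, which require strict convexity and an integer $s\ge4$. We also show that the condition cannot be relaxed except on a nowhere dense set of profiles.
\end{abstract}

\setcounter{tocdepth}{2}
\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

Flows in pipes, in blood vessels and in thin layers of the ocean vary much more slowly along the domain than across it. For an ideal fluid, the resulting approximation is the hydrostatic Euler system. In a planar channel this system is locally solvable for analytic data \cite{KTVZ11}. In finite regularity it is solvable when the velocity profiles are strictly convex \cite{Bre99,MW12}, and the two hypotheses can be used in different regions \cite{KMVW14}. Convexity also allows one to justify the hydrostatic limit \cite{Gre99,Bre03,MW12}. Some hypothesis is needed, because the problem is ill-posed in Sobolev spaces near certain shear flows \cite{Ren09,HN16}. Strain and Wong \cite{SW16} derived the corresponding system for axisymmetric flows without swirl in a thin tube. They proved its well-posedness in $H^s$, for integers $s\ge4$, under the sign condition
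\begin{equation}\label{e:sign}
\Big(\frac1r\partial_r\Big)^2u^x\ge\sigma>0,
\end{equation}
which says that the axial velocity $u^x$ is strictly convex in $r^2$. This condition already fails for the Hagen--Poiseuille flow $u^x=1-r^2$.

In this paper we replace convexity by spectral stability. Our objectives are:
\begin{enumerate}[(i)]
\item to introduce an open class $\cS$ of stable profiles, which contains all strictly convex ones as well as profiles that are neither convex nor monotone (see Definition \ref{d:S} and Appendix \ref{app:examples});
\item to prove existence, uniqueness and continuous dependence in $H^s$, for every real $s>5/2$, when the initial profiles lie in $\cS$ (see Theorem \ref{t:main} and Sections \ref{s:apriori} and \ref{s:existence});
\item to prove that every profile outside the closure of $\cS$ is a limit of shear flows at which the conclusion of Theorem \ref{t:main} is false (see Theorem \ref{t:sharp} and Section \ref{s:sharp}).
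\end{enumerate}

The closest earlier work without convexity is Teshukov's theory of generalized hyperbolicity for long waves with a free surface \cite{Tes85}; see \cite{CEGP17} for an account. For monotone profiles it provides Riemann invariants and local solvability \cite{Tes92}, and an axisymmetric free boundary problem is solved in \cite{Str12}. The characteristic structure was also determined for free surface flows with one maximum \cite{TS95}, and for monotone flows between rigid walls \cite{Che98,KC12}. In kinetic theory, the related Vlasov--Benney equation is well-posed for smooth distributions that are single-humped \cite{BB13} or, more generally \cite{HR16}, stable in the sense of Penrose \cite{Pen60}. For monotone profiles our condition is the hyperbolicity condition of this literature, and our theorem is a rigid wall counterpart of Teshukov's. We know of no earlier Sobolev well-posedness result for profiles that are neither monotone nor convex or concave. The range $s>5/2$ appears to be new even under \eqref{e:sign}.

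The difficulty is that the radial velocity has one $x$-derivative fewer than the axial one. The cancellation that removes this loss in \cite{MW12,SW16} requires dividing by the second derivative of the profile, so it fails at an inflection point. The kinetic formulation \cite{Zak80} uses the reciprocal of the first derivative as a distribution function, which is unbounded at an extremum.

Our main tool is a pair of Riemann invariants for the linearized equation that remain well behaved at both kinds of points. One is transported by the fluid, and the other by the Vlasov flow in phase space. The first is the good unknown of the Prandtl equations \cite{AWXY15,MW15} with a nonlocal correction. This correction removes both the pressure and the singularity at an extremum; at a shear flow it gives an analogue of the wave operator of \cite{WZZ20}. The key step is to show that the two invariants together are equivalent to the $L^2$ norm of the vorticity, once the second is weighted suitably at the critical values of the profile.

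Section \ref{s:results} states the results. Section \ref{s:apriori} derives the a priori estimates, and Section \ref{s:existence} constructs the solutions. Section \ref{s:sharp} proves the sharpness statement. Appendix \ref{app:facts} lists the classical inequalities that we use, and Appendix \ref{app:examples} gives examples.

We close with our notation. We write $\T=\R/\Z$, $\Omega=\T\times(0,1)$ and $\HH=\{\im c>0\}$. The value at a real point of a function holomorphic in $\HH$ is its limit from above, and
\[
\cC\mu(c):=\int_\R\frac{\mu(\xi)}{\xi-c}\,d\xi
\]
is the Cauchy integral. Constants $C$ may change from line to line, and $a\simeq b$ means $C^{-1}a\le b\le Ca$.

\section{Vorticity Formulation and Main Results}\label{s:results}

We recall the equations in Subsection \ref{ss:vorticity}, and state the stability condition and the theorems in Subsection \ref{ss:main}.

\subsection{Vorticity Formulation}\label{ss:vorticity}
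The axisymmetric hydrostatic Euler equations for $(x,r)\in\T\times(0,1)$ are
\begin{equation}\label{e:AHEE}
\left\{\begin{aligned}
\partial_tu^x+u^x\partial_xu^x+u^r\partial_ru^x&=-\partial_xp,\qquad p=p(t,x),\\
\partial_xu^x+\tfrac1r\partial_r(ru^r)&=0,\\
ru^r|_{r=0,1}&=0 .
\end{aligned}\right.
\end{equation}
Following \cite{SW16}, put $y=r^2$, $u=u^x$ and $v=2ru^r$. Then \eqref{e:AHEE} becomes the planar hydrostatic Euler system on $\Omega$:
\begin{equation}\label{e:HE}
Du=-p_x,\qquad u_x+v_y=0,\qquad v|_{y=0,1}=0,
\end{equation}
where $D:=\partial_t+u\partial_x+v\partial_y$. The flux $\int_0^1u\,dy$ is independent of $(t,x)$, and a Galilean transformation makes it zero. For a function $w$ on $\Omega$ define
\begin{gather*}
U[w]:=\int_0^yw\,dy'-\int_0^1(1-y')w\,dy',\qquad V[w]:=-\partial_x\int_0^yU[w]\,dy',\\
\cQ(w):=U[w]w_x+V[w]w_y .
\end{gather*}
Thus $U[w]$ is the primitive of $w$ with zero mean in $y$, and $V[w]$ vanishes at $y=0,1$. The vorticity $\w:=u_y$ satisfies $u=U[\w]$, $v=V[\w]$ and $D\w=0$, that is,
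\begin{equation}\label{e:vort}
\w_t+\cQ(\w)=0 .
\end{equation}
Conversely, \eqref{e:vort} gives $\partial_yDu=0$, and integration in $y$ yields \eqref{e:HE} with $p=-\int_0^1u^2\,dy$. We therefore work with \eqref{e:vort}. We write $H^s=H^s(\Omega)$, in the variables $(x,y)$. For integer $s$ this is the space $H^s_L$ of \cite{SW16}, and $2\w=r^{-1}\partial_ru^x$ is the unknown used there.

\subsection{Main Results}\label{ss:main}
A \emph{profile} is a real function $u\in H^3(0,1)\subset C^{2,1/2}[0,1]$. Sets of profiles carry the $H^3$ topology. The \emph{dispersion function} of $u$ is
\[
F(c):=\int_0^1\frac{dy}{(u(y)-c)^2},\qquad c\in\HH .
\]
Its zeros are the speeds of the growing normal modes of the shear flow $u$.

\begin{defn}[Stable and Unstable Profiles]\label{d:S}
The \emph{singular points} of a profile $u$ are $0$, $1$ and the zeros of $u'$. The values of $u$ at these points are its \emph{singular values}. We call $u$ \emph{generic} if $u'(0)u'(1)\ne0$, if $u''\neq0$ at the zeros of $u'$, and if distinct singular points have distinct values. We denote by
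\begin{enumerate}[(i)]
\item $\cP$ the set of generic profiles satisfying the Penrose condition
\[
\inf_{c\in\HH}\,(1+|c|^2)\,|F(c)|>0;
\]
\item $\cR$ the set of profiles with $u''\ne0$ on $[0,1]$;
\item $\cU$ the set of profiles for which $F$ has a zero in $\HH$.
\end{enumerate}
The class of \emph{stable profiles} is $\cS:=\cP\cup\cR$.
\end{defn}

If $s>5/2$ and $\w\in H^s$, then $x\mapsto U[\w](x,\cdot)$ is a continuous family of profiles, which we call the profiles of $\w$. For a set $K$ of profiles and $M>0$, let
\[
H^s_{K,M}:=\big\{\w\in H^s;\ \|\w\|_{H^s}\le M\text{ and }U[\w](x,\cdot)\in K\text{ for all }x\in\T\big\}.
\]

\begin{thm}[Well-posedness for Stable Profiles]\label{t:main}
Let $s>5/2$ and $M>0$, and let $K\subset\cS$ be closed in $H^3(0,1)$. There are $T,C>0$, depending only on $s$, $K$ and $M$, such that the following hold.
\begin{enumerate}[(i)]
\item (Existence) For every $\w_0\in H^s_{K,M}$, equation \eqref{e:vort} has a solution
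\[
\w\in C([0,T];H^s)\cap C^1([0,T];H^{s-1}),\qquad \w(0)=\w_0 .
\]
Its profiles stay in $\cS$, and $\|\w(t)\|_{H^s}\le C\|\w_0\|_{H^s}$. If $\w_0\in H^{\bar s}$ for some $\bar s>s$, then $\w\in C([0,T];H^{\bar s})$.
\item (Uniqueness and Stability) Let $T'\le T$, and let $\tilde\w\in C([0,T'];H^s)$ be any solution of \eqref{e:vort} with norm at most $\tilde M$. Nothing is assumed about its profiles. Then, for $0\le s'<s$,
\[
\|\w-\tilde\w\|_{C([0,T'];H^{s'})}\le C_{s,s',K,M,\tilde M}\,\|\w_0-\tilde\w(0)\|_{L^2}^{1-s'/s}.
\]
\item (Continuous Dependence) The map $\w_0\mapsto\w$ is continuous from $H^s_{K,M}$, with the $H^s$ topology, to $C([0,T];H^s)$.
\end{enumerate}
\end{thm}

The proof occupies Sections \ref{s:apriori} and \ref{s:existence}.

\begin{rem}
\hfil
\begin{enumerate}[(i)]
\item (Admissible Data) The set $\cS$ is open by Proposition \ref{p:profile}, and $\T$ is compact. Hence every $\w_0\in H^s$ with profiles in $\cS$ is an interior point of some $H^s_{K,M}$. No smallness or closeness to a shear flow is required.
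\item (The Sign Condition) Condition \eqref{e:sign} corresponds to $K=\{u''\ge\sigma/4\}\subset\cR$. With this choice and an integer $s\ge4$ we recover the existence, uniqueness and stability in \cite[Theorem 2.1]{SW16} and in the planar theorem of \cite{MW12}. Bounds on $u_{yy}$ persist for a uniform time by \eqref{e:holder} below.
\item (Examples) The set $\cP$ contains a neighborhood of the Hagen--Poiseuille profile. It also contains non-monotone profiles with arbitrarily many inflection points, and profiles with both an interior maximum and an interior minimum. See Appendix \ref{app:examples}.
\end{enumerate}
\end{rem}

The second theorem shows that there is little room to enlarge $\cS$.

\begin{thm}[Sharpness of the Stability Condition]\label{t:sharp}
\hfil
\begin{enumerate}[(i)]
\item The sets $\cS$ and $\cU$ are open and disjoint, and their union is dense in $H^3(0,1)$. Every generic profile outside $\cP$ lies in the closure of $\cU$.
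\item Let $s>5/2$ and $\bar u\in\cU$, with $\bar\w:=\bar u'\in H^s(0,1)$. There are no $T,C>0$ such that every $\w_0$ in some $H^s$ neighborhood of $\bar\w$ generates a solution $\w\in C([0,T];H^s)$ of \eqref{e:vort} with
\[
\|\w(t)\|_{H^s}\le C,\qquad\|\w(t)-\bar\w\|_{L^2}\le C\|\w_0-\bar\w\|_{L^2}\qquad(0\le t\le T).
\]
\end{enumerate}
\end{thm}

The proof is given in Section \ref{s:sharp}.

\begin{rem}
\hfil
\begin{enumerate}[(i)]
\item (Earlier Ill-posedness Results) Part (ii) is a routine consequence of the instability found in \cite{Ren09}. A stronger failure near an analytic shear flow is proved in \cite{HN16}.
\item (Monotone Profiles) A profile with $u'\neq0$ on $[0,1]$ is generic. Hence it belongs to $\cS$ if and only if it is not a limit of unstable profiles.
\item (What Is Not Covered) A family $x\mapsto u_0(x,\cdot)$ may cross the nowhere dense set of non-generic profiles, for example where $u_0(x,0)=u_0(x,1)$. Theorem \ref{t:main} allows this only at strictly convex or strictly concave profiles. We do not claim that $5/2$ is optimal; it is the exponent above which $(u,v)$ is Lipschitz. We do not address the hydrostatic limit.
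\end{enumerate}
\end{rem}

\section{A Priori Estimates}\label{s:apriori}

This section estimates smooth solutions whose profiles are stable. There are four steps:
\begin{enumerate}[(i)]
\item Subsection \ref{ss:riemann} introduces the Riemann invariants and derives their equations;
\item Subsection \ref{ss:linear} deduces an $L^2$ estimate for the linearized equation;
\item Subsection \ref{ss:higher} applies it to derivatives and differences of solutions;
\item Subsection \ref{ss:profile} proves the bounds for a fixed profile used in the first two steps.
\end{enumerate}

\subsection{Riemann Invariants}\label{ss:riemann}
Let $u$ be a generic profile with singular points $0=y_0<y_1<\dots<y_{m+1}=1$ and singular values $c_j=u(y_j)$. For a function $h$ on $(0,1)$ put
\[
F_h(c):=\int_0^1\frac{h(y)\,dy}{(u(y)-c)^2},
\]
so that $F_1=F$. If $u\in\cP$, we also define
\begin{equation}\label{e:defs}
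\Phi_h:=\frac{F_h}{F},\qquad \Theta h:=\frac{h-\Phi_h\circ u}{u'},\qquad \Gamma h:=h'-u''\,\Theta h .
\end{equation}
These are complex valued and linear in $h$. Since $\Phi_1=1$, adding a real constant to $h$ does not change $\Theta h$, $\Gamma h$ or $\im\Phi_h$. For real $h$, the restriction of $\im\Phi_h$ to $\R$ vanishes outside the range of $u$. Our two invariants will be $\Gamma h$ and $\im\Phi_h$.

On an interval $J=[-L,L]$ containing the range of $u$ we use the norms
\begin{align*}
\|b\|_\rho^2&:=\int_J|b|^2\rho\,dc,\qquad\rho(c):=1+\sum_{j=1}^m|c-c_j|^{-3/2},\\
[\Phi]^2&:=\int_J|\Phi|^2dc+\sum_{j=1}^m\Big(|\Phi(c_j)|^2+\int_J\frac{|\Phi(c)-\Phi(c_j)|^2}{|c-c_j|^{3/2}}\,dc\Big).
\end{align*}

\begin{prop}[Estimates for a Fixed Profile]\label{p:profile}
Every $\bar u\in\cP$ has a neighborhood $\cN\subset\cP$ on which $m$ is constant, and there are $L,C>0$ with the following property. For all $u\in\cN$ and all real $h\in H^2(0,1)$, the function $\Phi_h$ is continuous on $\overline\HH$, $\Phi_h(c_j)=h(y_j)$ for every $j$, and
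\begin{align}
\sup|\Phi_h|&\le C\|h\|_{H^2},\label{e:sup}\\
\|\im\Phi_h\|_\rho+[\Phi_h]+\|\Theta h\|_{L^2}+\|\Gamma h\|_{L^2}&\le C\|h\|_{H^1}.\label{e:upper}
\end{align}
If moreover $\int_0^1h\,dy=0$, then
\begin{equation}\label{e:lower}
\|h\|_{H^1}\le C\big(\|\Gamma h\|_{L^2}+\|\im\Phi_h\|_\rho\big).
\end{equation}
\end{prop}

We postpone the proof to Subsection \ref{ss:profile} and turn to the dynamics. Let $\w$ be a smooth solution of \eqref{e:vort}. The linearized operator and the Vlasov vector field are
\[
\cL w:=Dw+\w_xU[w]+\w_yV[w],\qquad X:=\partial_t+c\,\partial_x-p_x\partial_c .
\]
For a smooth real function $w$, write $U=U[w]$, $V=V[w]$ and
\begin{equation}\label{e:g}
g:=DU+u_xU+\w V,\qquad\text{so that}\qquad g_y=\cL w .
\end{equation}
We apply \eqref{e:defs} at each $(t,x)$, with the profile $u(t,x,\cdot)$.

\begin{lem}[Transport Identities]\label{l:transport}
Suppose that $u(t,x,\cdot)\in\cN$ for all $(t,x)$ in a rectangle, with $\cN$ as in Proposition \ref{p:profile}. Then, over this rectangle,
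\begin{align}
X(c-c_j)&=-(c-c_j)\,u_x|_{y=y_j},\qquad 0\le j\le m+1,\label{e:Xc}\\
X\Phi_U&=\Phi_g-\Phi_{u_x}\Phi_U,\label{e:XPhi}\\
D\,\Gamma U&=\Gamma g-(U-\w\,\Theta U)\,\Gamma u_x .\label{e:DGamma}
\end{align}
Identity \eqref{e:XPhi} holds when $c\in\overline\HH$ is not a singular value, and \eqref{e:DGamma} holds when $u(t,x,y)$ is not one. The functions involved are smooth on these sets.
\end{lem}

\begin{proof}
The points $y_j(t,x)$ are smooth by the implicit function theorem. At $y=y_j$ we have $\partial_tc_j=u_t$, $\partial_xc_j=u_x$ and $v\w=0$. Hence $\partial_tc_j+c_j\partial_xc_j=-p_x$, which is \eqref{e:Xc}.

Let $c\in\HH$ and $W=u-c$. By \eqref{e:HE}, $XW=-u_xW-v\w$. For smooth $h$ it follows that
\[
X(hW^{-2})=(h_t+ch_x+2u_xh)W^{-2}-hv\,\partial_yW^{-2}.
\]
Integrating by parts in $y$ and using $v_y=-u_x$, we get
\[
XF_h=\int_0^1\frac{Dh+u_xh}{W^2}\,dy-\int_0^1\frac{h_x}{W}\,dy .
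\]
For $h=1$ this is $XF=F_{u_x}$. For $h=U$ we have $-\int U_xW^{-1}=\int V_yW^{-1}=\int\w VW^{-2}$, so $XF_U=F_g$. The quotient rule gives \eqref{e:XPhi} in $\HH$.

Near a real non-singular value $c_*$, split $h$ into a part supported where $u\ne c_*$ and parts supported in interior intervals where $\w\ne0$. The latter contribute Cauchy integrals of smooth compactly supported densities, which depend smoothly on $(t,x)$. So $F_h$ is smooth in $(t,x,c)$ up to the real axis there. Since $F\ne0$, identity \eqref{e:XPhi} extends to such points.

Because $Du=-p_x$, we have $D(\Phi_U\circ u)=(X\Phi_U)\circ u$. Together with $D\w=0$ and \eqref{e:g}, this gives
\begin{align*}
D\,\Theta U&=\Theta g-V-\w^{-1}\big(u_xU-(\Phi_{u_x}\Phi_U)\circ u\big)\\
&=\Theta g-V-U\,\Theta u_x-(\Phi_{u_x}\circ u)\,\Theta U .
\end{align*}
Also $Dw=g_y-\w_xU-\w_yV$ and $D\w_y=u_x\w_y-\w\w_x$. In $D\,\Gamma U=D(w-\w_y\Theta U)$ the terms containing $V$ cancel, and we are left with
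\[
D\,\Gamma U=\Gamma g-U\,\Gamma u_x+\big(\w\w_x-\w_y(u_x-\Phi_{u_x}\circ u)\big)\Theta U .
\]
The last coefficient equals $\w\,\Gamma u_x$, which proves \eqref{e:DGamma}.
\end{proof}

\subsection{Energy Estimate for the Linearized Equation}\label{ss:linear}
In this subsection and the next we fix $s_0\in(5/2,3)$, a closed set $K\subset\cS$ and $M>0$, and we assume:
\begin{equation}\label{e:hyp}
\w\text{ is a smooth solution on }[0,T],\quad T\le1,\quad\text{and }\w(t)\in H^{s_0}_{K,M}\text{ for all }t.
\end{equation}
Constants may depend on $s_0$, $K$ and $M$, but not otherwise on $\w$ or $T$. The Sobolev inequality in $x$ gives
\begin{equation}\label{e:sob}
\|f\|_{L^\infty_xL^2_y}\le C\|f\|_{H^{s_0-2}},\qquad\|f\|_{L^\infty_xL^2_y}\le\|f\|_{L^2}+\|f_x\|_{L^2}.
\end{equation}
Consequently $u$ is bounded in $L^\infty_xH^3_y$ and $u_x$ is bounded in $L^\infty_xH^2_y$. In particular $u$, $u_x$, $\w$, $\nabla\w$ and $D\w_y$ are bounded.

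Choose $s_1\in(5/2,s_0)$. The set $H^{s_0}_{K,M}$ is compact in $H^{s_1}$, which embeds in $C^{s_1-5/2}(\T;H^2(0,1))$. Hence the profiles of all its elements form a compact set $K^*\subset\cS$. Interpolating between $\|\w_t\|_{L^2}\le C$ and $\|\w\|_{H^{s_0}}\le M$, we also find $\delta>0$ such that
\begin{equation}\label{e:holder}
\|u(t,x,\cdot)-u(t',x',\cdot)\|_{H^3}\le C\big(|t-t'|+|x-x'|\big)^\delta .
\end{equation}

\begin{prop}[Linear Estimate]\label{p:linear}
Assume \eqref{e:hyp}. Every $w\in C([0,T];H^1)\cap C^1([0,T];L^2)$ satisfies
\[
\|w(t)\|_{L^2}\le C\|w(0)\|_{L^2}+C\int_0^t\|\cL w\|_{L^2}\,dt' .
\]
\end{prop}

\begin{proof}
By density we may take $w$ smooth and real. Cover $K^*$ by finitely many open sets, each of which is either a neighborhood $\cN$ from Proposition \ref{p:profile} or a set on which $|u''|$ has a positive lower bound. By \eqref{e:holder} and the Lebesgue number lemma, there is $\tau>0$ such that over any square of side $\tau$ in $(t,x)$ the profiles stay in one of these sets. It suffices to prove the estimate on a time interval of length at most $\tau$, and then to iterate it.

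Take a smooth partition of unity on $\T$ whose members $\varphi\ge0$ are supported in open arcs of length $\tau$. For each $\varphi$ we shall find a density $e(t,x)\simeq\|w(t,x,\cdot)\|_{L^2_y}^2$ such that
\begin{equation}\label{e:local}
\Big[\int_\T\varphi\,e\,dx\Big]_{t_1}^{t_2}\le C\int_{t_1}^{t_2}\|w\|_{L^2}\big(\|w\|_{L^2}+\|\cL w\|_{L^2}\big)\,dt .
\end{equation}
Summing over $\varphi$ and applying Gr\"onwall's inequality then finishes the proof.

\emph{Case 1: $|\w_y|$ is bounded below.} As in \cite{MW12}, take $e=\int_0^1w^2|\w_y|^{-1}dy$. Multiply $Dw=\cL w-\w_xU-\w_yV$ by $\varphi w/|\w_y|$ and integrate. The function $D(\varphi/|\w_y|)$ is bounded. The only term containing $V$ is, up to sign,
\[
\iint\varphi\,Vw\,dydx=\iint\varphi\,U_xU\,dydx=-\frac12\iint\varphi'U^2\,dydx .
\]
This proves \eqref{e:local}.

\emph{Case 2: the profiles lie in $\cN$.} Put $b=\im\Phi_U$ and
\[
e=\|\Gamma U\|_{L^2_y}^2+\|b\|_\rho^2 .
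\]
By \eqref{e:upper} and \eqref{e:lower}, $e\simeq\|U\|^2_{H^1_y}\simeq\|w\|^2_{L^2_y}$. We claim that, at each $(t,x)$,
\begin{equation}\label{e:sources}
\|D\,\Gamma U\|_{L^2_y}+\|Xb\|_\rho\le C\big(\|w\|_{L^2_y}+\|\cL w\|_{L^2_y}\big).
\end{equation}
We estimate the right sides of \eqref{e:XPhi} and \eqref{e:DGamma}. Applying \eqref{e:upper} to $g-\int_0^1g\,dy$ and using \eqref{e:g}, we get $\|\Gamma g\|_{L^2_y}+\|\im\Phi_g\|_\rho\le C\|\cL w\|_{L^2_y}$. By \eqref{e:sup} and \eqref{e:upper} for $h=u_x$,
\[
\sup|\Phi_{u_x}|+\|\im\Phi_{u_x}\|_\rho+\|\Gamma u_x\|_{L^2_y}+\|\w\,\Gamma u_x\|_{L^\infty_y}\le C .
\]
Hence the last term of \eqref{e:DGamma} has $L^2_y$ norm at most $C\|U\|_{L^\infty_y}+C\|\Theta U\|_{L^2_y}\le C\|w\|_{L^2_y}$. Next, $\|\Phi_{u_x}\Phi_U\|_{L^2(J)}\le C[\Phi_U]$. To handle the weight $|c-c_j|^{-3/2}$ we use that $\Phi_U(c_j)$ is real:
\[
\im(\Phi_{u_x}\Phi_U)=\im\big(\Phi_{u_x}(\Phi_U-\Phi_U(c_j))\big)+\Phi_U(c_j)\im\Phi_{u_x}.
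\]
Thus $\|\im(\Phi_{u_x}\Phi_U)\|_\rho\le C[\Phi_U]\le C\|w\|_{L^2_y}$, and \eqref{e:sources} follows.

To integrate across the singular values, let $\theta:\R\to[0,1]$ be smooth, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. Set
\[
\theta_\e(t,x,c):=\prod_{j=0}^{m+1}\theta\Big(\frac{c-c_j(t,x)}{\e}\Big).
\]
By \eqref{e:Xc}, $X\theta_\e$ is bounded uniformly in $\e$ and tends to zero pointwise as $\e\to0$. The same is true of $D(\theta_\e\circ u)=(X\theta_\e)\circ u$. Identity \eqref{e:Xc} also gives $|X\rho|\le C\rho$.

The functions $\varphi\,(\theta_\e\circ u)|\Gamma U|^2$ and $\varphi\,\theta_\e\rho\,b^2$ are smooth, and the second has compact support in $c$. The fields $D$ and $X$ are divergence free, and $D$ is tangent to $y=0,1$. Apply $D$ to the first function and $X$ to the second, and integrate in all variables. As $\e\to0$, the terms with a derivative on $\theta_\e$ tend to zero by dominated convergence. The other terms are bounded by \eqref{e:sources} and $|X\rho|\le C\rho$. This proves \eqref{e:local}.
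\end{proof}

\subsection{Higher Order Estimates and $L^2$ Comparison}\label{ss:higher}
We now apply Proposition \ref{p:linear} to the nonlinear problem. Let $N_k(t):=\max_{|\alpha|\le k}\|\partial^\alpha\w(t)\|_{L^2}$, where $\partial^\alpha=\partial_x^{\alpha_1}\partial_y^{\alpha_2}$.

\begin{prop}[Higher Order Estimates]\label{p:higher}
Assume \eqref{e:hyp}. For every integer $k\ge3$,
\begin{equation}\label{e:tame}
\|\w(t)\|_{H^k}\le C_k\|\w(0)\|_{H^k}.
\end{equation}
Moreover, with $C$ independent of $k$,
\begin{equation}\label{e:allorders}
N_k(t)\le CN_k(0)+C\int_0^t\Big(N_k+\sum_{1\le i\le k/2}\binom ki N_{i+2}N_{k-i+1}\Big)dt' .
\end{equation}
\end{prop}

\begin{proof}
The $L^2$ norm of $\w$ is conserved. For $1\le|\alpha|\le k$ put $\mathbf u=(u,v)$ and
\[
R_\alpha:=\sum_{0<\beta<\alpha}\binom\alpha\beta\,\partial^\beta\mathbf u\cdot\nabla\partial^{\alpha-\beta}\w .
\]
If $\alpha_2=0$, then $\cL\partial^\alpha\w=-R_\alpha$ and Proposition \ref{p:linear} applies. If $\alpha_2\ge1$, we use the usual energy estimate for $D\partial^\alpha\w=-\partial^\alpha\mathbf u\cdot\nabla\w-R_\alpha$. In this case $\partial^\alpha v$ is, up to sign, a derivative of $u$ of order $|\alpha|$, so $\|\partial^\alpha\mathbf u\|_{L^2}\le CN_k$. Altogether,
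\begin{equation}\label{e:Nk}
N_k(t)\le CN_k(0)+C\int_0^t\Big(N_k+\max_{|\alpha|\le k}\|R_\alpha\|_{L^2}\Big)dt',
\end{equation}
with $C$ independent of $k$.

For each $x$, the norm $\|\partial^\beta\mathbf u\|_{L^\infty_y}$ is bounded by a sum of at most four terms $\|\partial^\gamma\w\|_{L^2_y}$ with $|\gamma|\le|\beta|+1$. So the $L^2_y$ norm of a product in $R_\alpha$ is controlled by products of $L^2_y$ norms of two derivatives of $\w$. Their orders are at most $i+1$ and $k-i+1$, where $i=\min(|\beta|,|\alpha-\beta|)\in[1,k/2]$. We estimate the first factor in $L^\infty_x$ and the second in $L^2_x$.

The second inequality in \eqref{e:sob} bounds the product by $CN_{i+2}N_{k-i+1}$. Since $\sum_{|\beta|=j}\binom\alpha\beta=\binom{|\alpha|}{j}$, this proves \eqref{e:allorders}. The first inequality in \eqref{e:sob} bounds the product by
\[
C_k\|\w\|_{H^{s_0+i-1}}\|\w\|_{H^{k-i+1}}\le C_k\|\w\|_{H^{s_0}}\|\w\|_{H^k},
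\]
where we interpolated, using $0\le i-1\le k-3<k-s_0$. Now \eqref{e:tame} follows from \eqref{e:Nk} and Gr\"onwall's inequality.
\end{proof}

\begin{prop}[$L^2$ Comparison]\label{p:compare}
Assume \eqref{e:hyp}, and let $\tilde\w\in C([0,T];H^{s_0})$ be any solution of \eqref{e:vort} with norm at most $\tilde M$. Then
\[
\|\tilde\w(t)-\w(t)\|_{L^2}\le C_{\tilde M}\|\tilde\w(0)-\w(0)\|_{L^2}.
\]
\end{prop}

\begin{proof}
The difference $w=\tilde\w-\w$ satisfies $\cL w=-\cQ(w)$. Estimate $U[w]$ and $V[w]$ in $L^2_xL^\infty_y$, and $\nabla w$ in $L^\infty_xL^2_y$. By \eqref{e:sob} and interpolation,
\begin{equation}\label{e:Q}
\|\cQ(w)\|_{L^2}\le C\|w\|_{H^1}\|w\|_{H^{s_0-1}}\le C\|w\|_{L^2}\|w\|_{H^{s_0}} .
\end{equation}
The claim follows from Proposition \ref{p:linear} and Gr\"onwall's inequality.
\end{proof}

\subsection{Estimates for a Fixed Profile}\label{ss:profile}
It remains to prove Proposition \ref{p:profile}. We begin by describing $F_h$ near the singular values. For this purpose $\bar u$ may be any generic profile.

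Let $\bar y_j$ be the singular points of $\bar u$. Choose closed intervals $I_0,\dots,I_{m+1}\subset[0,1]$ whose relative interiors cover $[0,1]$, such that $\bar y_j$ is the only singular point in $I_j$. Let $\{\chi_j\}$ be a smooth partition of unity subordinate to these interiors. Let $\cN$ be a small ball about $\bar u$. Then each $u\in\cN$ is generic, its singular points $y_j$ are close to the $\bar y_j$, $\chi_j=1$ near $y_j$, and
\[
|u'(y)|\simeq\prod_{j=1}^m|y-y_j| .
\]
All constants below are uniform on $\cN$. Fix $L$ so large that $|u|\le L/2$, and that $|c^2F(c)-1|\le1/2$ for $|c|\ge L$. Put $\HH_L=\{c\in\overline\HH;\ |c|\le L\}$.

For $j\in\{0,m+1\}$ let $Z_j=c-c_j$. For $1\le j\le m$ let $Z_j=\zeta_j^3$, where $\zeta_j\in\HH$ is the square root of $\pm(c-c_j)$ and the sign is that of $u''(y_j)$. The function $\zeta_j$ extends to a $C^{1/2}$ function on $\HH_L$.

\begin{lem}[Local Singularities]\label{l:local}
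Let $f=\chi_jh$ with $h\in H^2(0,1)$. Then
\[
\|Z_jF_f\|_{C^{1/4}(\HH_L)}\le C\|h\|_{H^2},\qquad(Z_jF_f)(c_j)=\kappa_jh(y_j),
\]
where $\kappa_j\ne0$ does not depend on $h$. Furthermore,
\begin{align}
\int_J|Z_jF_f|^2\,dc&\le C\|h\|_{H^1}^2&&\text{if }j\in\{0,m+1\},\label{e:L2bdry}\\
\int_J\frac{|Z_jF_f|^2}{|c-c_j|^{3/2}}\,dc&\le C\|h\|_{H^1}^2&&\text{if }1\le j\le m\text{ and }h(y_j)=0.\label{e:L2crit}
\end{align}
\end{lem}

\begin{proof}
We use the facts listed in Proposition \ref{p:facts}.

\emph{Endpoints.} Let $j=0$; the other endpoint is the same up to a sign. Integration by parts gives
\[
Z_0F_f=-\frac{h(0)}{u'(0)}+(c-c_0)\,\cC\mu(c),\qquad\mu(u(y)):=\frac{(f/u')'(y)}{|u'(y)|}\quad(y\in I_0),
\]
with $\mu=0$ outside $u(I_0)$. Since $\|\mu\|_{L^2}\le C\|h\|_{H^1}$, we obtain \eqref{e:L2bdry}. The function $(\xi-c_0)\mu$ has $C^{1/2}(\R)$ norm at most $C\|h\|_{H^2}$, and
\[
(c-c_0)\,\cC\mu=\cC[(\xi-c_0)\mu]-\int\mu\,d\xi .
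\]
This expression is therefore $C^{1/2}$ on $\HH_L$, and it vanishes at $c_0$. So $\kappa_0=-1/u'(0)$.

\emph{Critical points.} Let $1\le j\le m$. By Taylor's formula, the functions
\[
A=\frac{u-c_j}{(y-y_j)^2},\qquad B=\frac{u'}{y-y_j}
\]
are bounded in $C^{1/2}(I_j)$. They are also bounded away from zero. Put $z=(y-y_j)|A|^{1/2}$ and $q=(u-c_j)/u'$. Then $u-c_j=\pm z^2$, and
\[
z'=\frac{|B|}{2|A|^{1/2}},\qquad q'=1-\frac{Au''}{B^2}.
\]
Thus $z$ is a $C^{1,1/2}$ coordinate on $I_j$. Also $q\in C^{1,1/2}(I_j)$, $q(y_j)=0$ and $q'(y_j)=1/2$. Writing $c-c_j=qu'-(u-c)$ and integrating by parts, we get
\begin{equation}\label{e:ibp}
(c-c_j)F_f=\int\frac{(qf)'-f}{u-c}\,dy .
\end{equation}
Let $\mu(z)=(qf'+(q'-1)f)/z'$, extended by zero, and let $\mu_e$ be its even part. With $\zeta=\zeta_j$, identity \eqref{e:ibp} reads
\[
\zeta^2F_f=\int\frac{\mu(z)\,dz}{z^2-\zeta^2}=\frac{\cC\mu_e(\zeta)}{\zeta},\qquad\text{that is,}\qquad Z_jF_f=\cC\mu_e(\zeta).
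\]
Since $\|\mu_e\|_{C^{1/2}}\le C\|h\|_{H^2}$, the $C^{1/4}$ bound in $c$ follows. At $c=c_j$ the value is $i\pi\mu_e(0)=-i\pi h(y_j)/(2z'(y_j))$.

If $h(y_j)=0$, Hardy's inequality gives $\|\mu_e/z\|_{L^2}\le C\|h\|_{H^1}$. As $\mu_e/z$ is odd, $\cC\mu_e(\zeta)=\zeta\,\cC[\mu_e/z](\zeta)$. For real $c$, the point $\zeta$ lies on a real half-axis or on the positive imaginary axis, and $|dc|=2|\zeta||d\zeta|$. The integral in \eqref{e:L2crit} is therefore at most $2\int|\cC[\mu_e/z]|^2|d\zeta|$, taken over these two rays. This is bounded by $C\|\mu_e/z\|_{L^2}^2$.
\end{proof}

Set $Z=\prod_{j=0}^{m+1}Z_j$ and $G_h=ZF_h$. Summing over $j$ in Lemma \ref{l:local}, we obtain
\begin{equation}\label{e:G}
\|G_h\|_{C^{1/4}(\HH_L)}\le C\|h\|_{H^2},\qquad G_h(c_j)=G_1(c_j)\,h(y_j),\qquad G_1(c_j)\ne0 .
\end{equation}
In particular $|F|\to\infty$ at the singular values. Since $c^2F\to1$ at infinity, compactness gives the following criterion.

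\begin{lem}[Criterion for the Penrose Condition]\label{l:criterion}
A generic profile belongs to $\cP$ if and only if $G_1\neq0$ on $\HH_L$. Equivalently, $F$ vanishes neither in $\HH$ nor at a real non-singular value.
\end{lem}

\begin{proof}[Proof of Proposition \ref{p:profile}]
\emph{Step 1: openness and the pointwise bound.} Let $\bar u\in\cP$. As $u\to\bar u$, the functions $G_1$ converge pointwise in $\HH$, and hence uniformly on $\HH_L$ by \eqref{e:G}. After shrinking $\cN$ we have $|G_1|\ge1/C$ on $\HH_L$, so $\cN\subset\cP$. On $\HH_L$ we have $\Phi_h=G_h/G_1$, while
\begin{equation}\label{e:infty}
\Big|\Phi_h(c)-\int_0^1h\,dy\Big|\le\frac{C\|h\|_{L^1}}{|c|}\qquad\text{for }|c|\ge L .
\end{equation}
Continuity, the identity $\Phi_h(c_j)=h(y_j)$ and \eqref{e:sup} now follow from \eqref{e:G}.

\emph{Step 2: the upper bound.} Write
\[
h=\ell+h^\circ,\qquad\ell:=\sum_{j=1}^mh(y_j)\chi_j ,
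\]
so that $h^\circ$ vanishes at $y_1,\dots,y_m$. On $J$, the function $|Z/Z_j|^2\rho$ is at most $C$ if $j\in\{0,m+1\}$, and at most $C|c-c_j|^{-3/2}$ otherwise. Hence \eqref{e:L2bdry} and \eqref{e:L2crit} give
\[
[\Phi_{h^\circ}]=\|\Phi_{h^\circ}\|_\rho\le C\|G_{h^\circ}\|_\rho\le C\|h\|_{H^1}.
\]
For $1\le j\le m$, the function $\ell-h(y_j)$ is a combination of the $\chi_i$ with $i\neq j$. For these $i$ we have $|\Phi_{\chi_i}|\le C|Z/Z_i|\le C|c-c_j|^{3/2}$ on $J$. Thus $[\Phi_\ell]\le C\|h\|_{L^\infty}$, and so $[\Phi_h]\le C\|h\|_{H^1}$. Since each $\Phi_h(c_j)$ is real, $\|\im\Phi_h\|_\rho\le[\Phi_h]$.

We next claim that
\begin{equation}\label{e:compose}
\|\ell\|_{H^1}+\Big\|\frac{\ell-\Phi_h\circ u}{u'}\Big\|_{L^2}\le C[\Phi_h].
\end{equation}
The first term is bounded because $h(y_j)=\Phi_h(c_j)$. On $I_0$ and $I_{m+1}$ we have $|u'|\simeq1$, and the substitution $c=u(y)$ bounds the second. On the other intervals $I_j$ we have $|\ell-\Phi_h(c_j)|\le C[\Phi_h]|u'|$ and $|u'|\simeq|u-c_j|^{1/2}$. The same substitution, made on each side of $y_j$, gives
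\[
\int_{I_j}\frac{|\Phi_h\circ u-\Phi_h(c_j)|^2}{|u'|^2}\,dy\le C\int_J\frac{|\Phi_h-\Phi_h(c_j)|^2}{|c-c_j|^{3/2}}\,dc .
\]
This proves \eqref{e:compose}. Finally $\Theta h=h^\circ/u'+(\ell-\Phi_h\circ u)/u'$, and $\|h^\circ/u'\|_{L^2}\le C\|h\|_{H^1}$ by Hardy's inequality. This completes the proof of \eqref{e:upper}.

\emph{Step 3: recovering $\Phi_h$.} Assume $\int_0^1h\,dy=0$. Put $b=\im\Phi_h|_\R$ and $E=\|\Gamma h\|_{L^2}+\|b\|_\rho$. By \eqref{e:infty} and Cauchy's formula, $\pi\Phi_h=\cC b$. For $1\le j\le m$, the function $b_j=b/(\xi-c_j)$ satisfies
\[
\|b_j\|_{L^1}^2+\int|b_j|^2|\xi-c_j|^{1/2}d\xi\le CE^2 .
\]
Letting $c\to c_j$ vertically, we find $\pi\Phi_h(c_j)=\int b_j\,d\xi$. It follows that
\[
\pi\big(\Phi_h(c)-\Phi_h(c_j)\big)=(c-c_j)\,\cC b_j(c).
\]
The Cauchy integral is bounded on $L^2(d\xi)$ and on $L^2(|\xi-c_j|^{1/2}d\xi)$. Therefore
\begin{equation}\label{e:PhiE}
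[\Phi_h]+\sup_{\im c\ge1}|\Phi_h(c)|\le CE .
\end{equation}

\emph{Step 4: recovering $h$.} By the definition of $\Gamma h$,
\[
u'\Big(\frac{h^\circ}{u'}\Big)'=\Gamma h-\ell'+u''\,\frac{\ell-\Phi_h\circ u}{u'}=:\psi ,
\]
and $\|\psi\|_{L^2}\le CE$ by \eqref{e:compose} and \eqref{e:PhiE}. Let $0\le j\le m$, and let $\hat y_j$ be the midpoint of $(y_j,y_{j+1})$. On this interval
\[
h^\circ=a_ju'+u'\int_{\hat y_j}^y\frac{\psi}{u'}\,dy'
\]
for some constant $a_j$. By the dual Hardy inequality, the integral has $L^2$ norm at most $CE$. The derivative of the last term is $\psi+u''\int_{\hat y_j}^y\psi/u'$, so that term has $H^1$ norm at most $CE$.

Let $h^\sharp$ equal $a_ju'$ on each $(y_j,y_{j+1})$. It belongs to $H^1(0,1)$, because $u'$ vanishes at $y_1,\dots,y_m$. We have shown that $\|h-h^\sharp\|_{H^1}\le CE$. With $a_{-1}=a_{m+1}=0$, direct integration gives
\[
\sum_{j=0}^{m+1}\frac{a_j-a_{j-1}}{c_j-c}=F_{h^\sharp}(c)=F(c)\Phi_h(c)-F_{h-h^\sharp}(c).
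\]
By \eqref{e:PhiE}, the right side is bounded by $CE$ at the points $c=i,2i,\dots,(m+2)i$. The values $c_j$ are uniformly separated, so the resulting Cauchy matrix has a uniformly bounded inverse. Hence $|a_j|\le CE$ for all $j$, and \eqref{e:lower} follows.
\end{proof}

\section{Existence}\label{s:existence}

This section proves Theorem \ref{t:main}. Lemma \ref{l:transport} relies on the exact equations for the background flow, so we regularize the data and leave the equation unchanged. Subsection \ref{ss:analytic} constructs analytic solutions, and Subsection \ref{ss:limit} passes to the limit.

\subsection{Analytic Solutions}\label{ss:analytic}
For $0<\varrho\le1$, consider the complex domain
\[
\{|\im x|<\varrho\}\times\{\operatorname{dist}(y,[0,1])<\varrho\}.
\]
Let $B_\varrho$ be the space of holomorphic functions on it that are periodic in $x$, real at real points, and have finite norm $\|f\|_\varrho=\sup(|f|+|f_x|+|f_y|)$. On this domain $|U[f]|+|V[f]|\le C\|f\|_\varrho$. Cauchy's estimates then give
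\[
\|\cQ(f)-\cQ(\tilde f)\|_{\varrho'}\le\frac{C(\|f\|_\varrho+\|\tilde f\|_\varrho)}{\varrho-\varrho'}\,\|f-\tilde f\|_\varrho\qquad(\varrho'<\varrho).
\]
This is the hypothesis of the abstract Cauchy--Kovalevskaya theorem \cite{Nis77}. That theorem gives, for each datum in $B_\varrho$, a solution of \eqref{e:vort} in $C^1([0,t_0];B_{\varrho/2})$. The time $t_0$ and a bound for the solution depend only on $\varrho$ and on a bound for the datum. We call a solution \emph{analytic} if, locally in time, it is $C^1$ with values in some $B_\varrho$. Such solutions are smooth.

As for the Euler equations \cite{BB77}, analyticity lasts as long as the Sobolev estimates do.

\begin{lem}[Propagation of Analyticity]\label{l:analytic}
Let $s_0\in(5/2,3)$, and let $K\subset\cS$ be closed. An analytic solution on $[0,T_*)$, $T_*\le1$, with values in $H^{s_0}_{K,M}$ extends as an analytic solution beyond $T_*$.
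\end{lem}

\begin{proof}
Put $\beta_n=N_{n+3}/n!$. For $k=n+3$ and $1\le i\le k/2$,
\[
\binom ki\frac{(i-1)!\,(k-i-2)!}{(k-3)!}=\frac{k(k-1)(k-2)}{i(k-i)(k-i-1)}\le4k .
\]
Hence \eqref{e:allorders} gives, for $n\ge1$ and some $C_0\geq1$ independent of $n$,
\[
\beta_n(t)\le C_0\beta_n(0)+C_0n\int_0^t\Big(\beta_n+\sum_{l=0}^n\beta_l\beta_{n-l}\Big)dt' .
\]
By \eqref{e:tame}, $\beta_0\le\Lambda$ on $[0,T_*)$ for some $\Lambda\ge1$. Let
\[
\bar\beta_n(t)=\Lambda a^ne^{\lambda nt}(n+1)^{-2}.
\]
Since the datum is analytic, we can choose $a$ so that $C_0\beta_n(0)\le\bar\beta_n(0)/2$ for all $n\ge1$. Note that $\sum_l\bar\beta_l\bar\beta_{n-l}\le C\Lambda\bar\beta_n$. So if $\beta_l\le\bar\beta_l$ on $[0,t]$ for all $l\le n$, then
\[
\beta_n(t)\le\Big(\frac12+\frac{C\Lambda}{\lambda}\Big)\bar\beta_n(t).
\]
Take $\lambda=4C\Lambda$. Induction on $n$ and continuity in $t$ show that $\beta_n\le\bar\beta_n$ on $[0,T_*)$ for every $n$.

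By the Sobolev inequality and Taylor expansion, $\w(t)$ is therefore bounded in a fixed space $B_\varrho$ for $t<T_*$. We restart the solution at a time close to $T_*$. The two solutions agree on their overlap by Proposition \ref{p:compare}.
\end{proof}

\subsection{Existence via Analytic Approximation}\label{ss:limit}
We pass to the limit by the method of Bona and Smith \cite{BS75}, in the dyadic form of \cite{IT23}.

\begin{proof}[Proof of Theorem \ref{t:main}]
Fix $s_0\in(5/2,\min(s,3))$ and an integer $k>s$. The profiles of the elements of $H^s_{K,M}$ lie in a compact subset of the open set $\cS$. Hence there are $\eta,M_1>0$ and a closed set $K_1\subset\cS$ such that
\[
\w_0\in H^s_{K,M}\ \text{ and }\ \|f-\w_0\|_{H^{s_0}}\le\eta\quad\Longrightarrow\quad f\in H^{s_0}_{K_1,M_1}.
\]
We use Section \ref{s:apriori} and Lemma \ref{l:analytic} with the parameters $s_0$, $K_1$ and $M_1$.

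\emph{Step 1: regularized data.} Extend $\w_0$ to the torus $\T\times(\R/3\Z)$ by a linear operator that is bounded on all Sobolev spaces of nonnegative order. Let $\w_0^n$ be the restriction to $\Omega$ of its Fourier truncation to frequencies at most $2^n$. For $n\ge1$ define
\[
\gamma_n:=2^{n(s-k)}\|\w_0^n\|_{H^k}+2^{ns}\|\w_0^n-\w_0^{n-1}\|_{L^2}.
\]
Each $\gamma_n$ is a seminorm of $\w_0$. We use two standard inequalities, the second for an arbitrary finite family $d_n\in H^k$:
\begin{gather}
\sum_n\gamma_n^2\le C\|\w_0\|_{H^s}^2,\label{e:envelope}\\
\Big\|\sum_nd_n\Big\|_{H^s}^2\le C\sum_n\big(2^{ns}\|d_n\|_{L^2}+2^{n(s-k)}\|d_n\|_{H^k}\big)^2 .\label{e:sum}
\end{gather}
Both follow by decomposing the extensions into dyadic blocks and applying Young's inequality for sequences, since $0<s<k$.

\emph{Step 2: a uniform lifespan.} Let $\w^n$ be the maximal analytic solution with datum $\w_0^n$, and let $d_n=\w^n-\w^{n-1}$. Say that $\w^n$ is \emph{confined} on $[0,t]$ if it exists there and satisfies $\|\w^n-\w_0\|_{H^{s_0}}\le\eta$. Suppose that $\w^{n-1}$ and $\w^n$ are confined on $[0,t]$, with $t\le1$. Then \eqref{e:tame} and Proposition \ref{p:compare} give
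\begin{equation}\label{e:dn}
2^{ns}\|d_n\|_{L^2}+2^{n(s-k)}\|d_n\|_{H^k}\le C(\gamma_{n-1}+\gamma_n)\qquad\text{on }[0,t].
\end{equation}
By interpolation, $\|d_n\|_{H^{s_0}}\le C_12^{-n(s-s_0)}$ there, with $C_1=C_1(s,K,M)$.

Choose $n_0=n_0(s,K,M)\ge1$ so that
\[
\sum_{n>n_0}C_12^{-n(s-s_0)}\le\frac\eta4,\qquad\|\w_0^n-\w_0\|_{H^{s_0}}\le\frac\eta4\quad\text{for }n\ge n_0 .
\]
The data $\w_0^{n_0}$ form a bounded subset of $B_1$. So there is $T=T(s,K,M)\le1$ such that $\|\w^{n_0}-\w_0\|_{H^{s_0}}\le\eta/2$ on $[0,T]$.

Assume that $\w^{n_0},\dots,\w^{n-1}$ are confined on $[0,T]$. As long as $\w^n$ is confined, summing the bounds for $d_{n_0+1},\dots,d_n$ gives $\|\w^n-\w_0\|_{H^{s_0}}\le3\eta/4$. By continuity and Lemma \ref{l:analytic}, $\w^n$ is confined on all of $[0,T]$. By induction this holds for every $n\ge n_0$.

\emph{Step 3: existence.} By \eqref{e:envelope}--\eqref{e:dn}, the sequence $\w^n$ converges in $C([0,T];H^s)$. Its limit $\w$ satisfies
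\begin{equation}\label{e:tail}
\|\w-\w^n\|^2_{C([0,T];H^s)}\le C\sum_{l\ge n}\gamma_l^2\qquad(n\ge n_0).
\end{equation}
Since $H^{s-1}$ is an algebra, $\cQ$ is continuous from $H^s$ to $H^{s-1}$. Hence $\w$ solves \eqref{e:vort} and belongs to $C^1([0,T];H^{s-1})$. Its profiles lie in $K_1$. The $H^s$ bound follows from \eqref{e:tail} with $n=n_0$ and from \eqref{e:tame} for $\w^{n_0}$.

If $\w_0\in H^{\bar s}$, the same confined sequence satisfies \eqref{e:envelope}--\eqref{e:dn} with $\bar s$ in place of $s$ and with $k>\bar s$. It therefore converges in $C([0,T];H^{\bar s})$. This proves (i).

\emph{Step 4: stability and continuity.} Apply Proposition \ref{p:compare} to $\w^n$ and $\tilde\w$, and let $n\to\infty$. This gives (ii) for $s'=0$, and interpolation gives the other cases.

For fixed $n\geq n_0$, the map $\w_0\mapsto\w^n\in C([0,T];H^s)$ is continuous, by Proposition \ref{p:compare}, \eqref{e:tame} and interpolation. By \eqref{e:envelope}, the map $\w_0\mapsto(\gamma_l)$ is Lipschitz from $H^s$ to $\ell^2$. Hence the right side of \eqref{e:tail} tends to zero uniformly along any convergent sequence of data. This proves (iii).
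\end{proof}

\section{Sharpness of the Stability Condition}\label{s:sharp}

In this section we prove Theorem \ref{t:sharp}. The idea for part (i) is that a small reparametrization of the profile moves a real zero of $F$ into $\HH$.

\begin{proof}[Proof of Theorem \ref{t:sharp}]
If $c\in\HH$ and $F(c)=0$, then $\phi=(u-c)\int_0^y(u-c)^{-2}dy'$ is a nonzero solution of
\begin{equation}\label{e:rayleigh}
(u-c)\phi''=u''\phi,\qquad\phi(0)=\phi(1)=0 .
\end{equation}

(i) The set $\cR$ is clearly open, $\cP$ is open by Proposition \ref{p:profile}, and $\cU$ is open by Hurwitz's theorem. By definition $\cP\cap\cU=\emptyset$. Following Rayleigh, multiply \eqref{e:rayleigh} by $\bar\phi/(u-c)$, integrate and take imaginary parts. This gives $\int u''|\phi|^2|u-c|^{-2}dy=0$, so $\cR\cap\cU=\emptyset$. Generic profiles are dense, since smooth Morse functions are dense and their singular values can be moved independently. It therefore suffices to prove the last assertion of (i).

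Let $u$ be generic and in neither $\cP$ nor $\cU$. By Lemma \ref{l:criterion}, $F(c_*)=0$ at some real non-singular value $c_*$. Since $F>0$ at real points outside the range of $u$, we have $c_*=u(y_*)$ with $0<y_*<1$ and $u'(y_*)\ne0$.

Choose a smooth $h_1\ge0$, not identically zero, supported away from the finite set $u^{-1}(c_*)$. Then $F_{h_1}(c_*)>0$. Choose a smooth real $h_2$ supported near $y_*$, with $h_2(y_*)=0$ and $h_2'(y_*)=1$. Then $F_{h_2}=\int(h_2/u')'(u-c)^{-1}dy$, so $|\im F_{h_2}(c_*)|=\pi/u'(y_*)^2\ne0$. Thus $F_{h_1}(c_*)$ and $F_{h_2}(c_*)$ are linearly independent over $\R$.

By continuity, for small $\e>0$ there are real numbers $a_1,a_2$, tending to zero with $\e$, such that $h=a_1h_1+a_2h_2$ satisfies
\[
F_{1+h}(c_*+i\e)=0 .
\]
Let $Y(y)=\int_0^y(1+h)\big/\int_0^1(1+h)$. The dispersion function of $u\circ Y^{-1}$ is a positive multiple of $F_{1+h}$, so $u\circ Y^{-1}\in\cU$. As $\e\to0$, $Y$ tends to the identity in $C^\infty$, and hence $u\circ Y^{-1}\to u$ in $H^3$.

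(ii) We may assume that $\bar u$ has zero mean. Suppose that such $T$ and $C$ exist. The operator
\[
\mathcal Af:=\bar uf-\bar u''\int_0^yU[f]\,dy'
\]
is bounded on $L^2(0,1)$. By \eqref{e:rayleigh} it has an eigenvalue $c\in\HH$, with eigenfunction $\phi''$.

Fix an integer $n\ge1$ and a smooth complex function $f(y)$. Take $\w_0=\bar\w+2\e\re(e^{2\pi inx}f)$, and put $w=\w-\bar\w$. Then $w$ is $O(\e)$ in $L^2$ and bounded in $H^s$. By interpolation and \eqref{e:Q} with $s_0<s$, we have $\|\cQ(w)\|_{L^2}=o(\e)$ uniformly on $[0,T]$. The $n$-th Fourier coefficient of $w$ in $x$ therefore satisfies
\[
\partial_t\hat w+2\pi in\,\mathcal A\hat w=o(\e),\qquad\hat w(0)=\e f .
\]
Dividing by $\e$ and letting $\e\to0$, we obtain $\|e^{-2\pi inT\mathcal A}f\|_{L^2}\le\sqrt2\,C\|f\|_{L^2}$. By density this also holds for $f=\phi''$. Hence $e^{2\pi nT\im c}\le\sqrt2\,C$ for every $n$, which is impossible.
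\end{proof}

\appendix

\section{Properties of the Cauchy Integral}\label{app:facts}

We record the classical facts used in Subsection \ref{ss:profile}.

\begin{prop}[Classical Inequalities]\label{p:facts}
Let $\mu$ be integrable and supported in a fixed compact subset of $\R$.
\begin{enumerate}[(i)]
\item (Plemelj--Privalov, see \cite{Mus53}) We have $\|\cC\mu\|_{C^{1/2}(\overline\HH)}\le C\|\mu\|_{C^{1/2}(\R)}$. On $\R$,
\[
\cC\mu(c)=i\pi\mu(c)+\operatorname{p.v.}\int\frac{\mu(\xi)}{\xi-c}\,d\xi .
\]
\item (Power Weights, see \cite{HMW73}) The boundary value of $\cC$ is a bounded operator on $L^2(\R,|\xi|^a d\xi)$ for $|a|<1$.
\item (Hilbert's Inequality) We have $\int_0^\infty|\cC\mu(i\eta)|^2d\eta\le C\|\mu\|^2_{L^2}$.
\item (Hardy's Inequality and Its Dual) The functions $z^{-1}\int_0^z\mu\,d\xi$ and $\int_z^\infty\xi^{-1}\mu\,d\xi$ have $L^2(0,\infty)$ norm at most $2\|\mu\|_{L^2}$.
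\end{enumerate}
\end{prop}

\section{Examples of Stable Profiles}\label{app:examples}

This appendix exhibits profiles in $\cP\setminus\cR$, using Lemma \ref{l:criterion}. Recall that $F>0$ at real points outside the range of $u$. Since $\cP$ is open, it also contains all small $H^3$ perturbations of these profiles.

\begin{enumerate}[(i)]
\item (Hagen--Poiseuille Flow) For $u=1-y=1-r^2$ we have $F=1/(c(c-1))$, so $u\in\cP$.

\item (Fj\o rtoft Profiles; compare \cite{KC12}) Suppose that $u'>0$, and that $(y-y_*)u''>0$ for $y\ne y_*$, where $0<y_*<1$. Put $c_*=u(y_*)$ and $q=(u-c_*)/u'$. As in \eqref{e:ibp},
\[
-(c-c_*)F=\frac{q(1)}{u(1)-c}+\frac{-q(0)}{u(0)-c}+\int_0^1\frac{(u-c_*)u''}{(u')^2}\,\frac{dy}{u-c}.
\]
The right side has positive imaginary part in $\HH$ and on $(u(0),u(1))\setminus\{c_*\}$. At the remaining point,
\[
F(c_*)=-\Big[\frac1{u'(u-c_*)}\Big]_0^1-\int_0^1\frac{u''\,dy}{(u')^2(u-c_*)}<0 .
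\]
Hence $u\in\cP$.

\item (One Extremum and Many Inflection Points) Let $\beta$ be smooth, even and supported in $(-\frac13,\frac13)$, with $|\beta'|<1$. Define $u=z^2$, where $y=\frac13+z+\beta(z)$ and $-\frac13\le z\le\frac23$. This profile is generic, with singular values $\frac19$, $0$ and $\frac49$. Since $\beta'$ is odd, $F$ does not depend on $\beta$. Integration by parts gives
\[
-cF=\frac{1/6}{1/9-c}+\frac{1/3}{4/9-c}+\frac12\int_{-1/3}^{2/3}\frac{dz}{z^2-c}.
\]
The right side has positive imaginary part in $\HH$ and on $(0,\frac49)\setminus\{\frac19\}$, so $u\in\cP$. On the other hand,
\[
u_{yy}=\frac{2(1+\beta'-z\beta'')}{(1+\beta')^3}
\]
changes sign as often as we wish when $\beta$ oscillates rapidly.

\item (Two Extrema) Choose a smooth, positive, $2\pi$-periodic function $\nu$ with
\[
\nu(\vartheta)+\nu(\pi-\vartheta)=1+\cos^2\vartheta,\qquad\nu=|\cos\vartheta|\ \text{ on }[\tfrac{3\pi}4,\tfrac{5\pi}4].
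\]
Define $u=\sin\vartheta$ for $|\vartheta|\le\frac{3\pi}4$, with $dy$ proportional to $\nu\,d\vartheta$. This profile is generic. It has interior extrema $\pm1$ and boundary values $\pm1/\sqrt2$. Integrating over a full period and subtracting the missing arc, we see that $F$ is a positive multiple of
\[
\int_{-1}^1\frac{2-\xi^2}{\sqrt{1-\xi^2}}\,\frac{d\xi}{(\xi-c)^2}-\int_{-1/\sqrt2}^{1/\sqrt2}\frac{d\xi}{(\xi-c)^2}.
\]
Put $\tau=(1-c^{-2})^{-1/2}$, with $\re\tau\ge0$, and $a=1-2\sqrt2/\pi\in(0,1)$. The last expression equals
\[
\pi(\tau^3-1)-2\sqrt2\,\frac{\tau^2-1}{\tau^2+1}=\frac{\pi(\tau-1)}{\tau^2+1}\big(\tau^4+\tau^3+2\tau^2+a\tau+a\big).
\]
The quartic has positive coefficients and $2a>a^2+a$. By the Routh--Hurwitz criterion, all its roots have negative real part. Since $\tau\ne1$ for finite $c$, we conclude that $u\in\cP$.
\end{enumerate}

\end{document}
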